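\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Duffin--Schaeffer conjecture on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Duffin--Schaeffer conjecture for approximation by rational points lying on the two-dimensional unit sphere. Place a cap of radius $\psi(q)$ around every rational point with reduced denominator $q$, where $\psi$ is arbitrary. Then almost every point of the sphere lies in infinitely many caps if and only if the total area of the caps is infinite. In that case we also obtain an asymptotic formula for the number of solutions. Earlier results of this kind, by Kleinbock and Merrill, by Ghosh, Gorodnik and Nevo, and by others, needed either regularity of $\psi$ or extra divergence.
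\end{abstract}

\subjclass[2020]{11J83, 11K60, 11N36, 11R52}
\keywords{Intrinsic Diophantine approximation, Duffin--Schaeffer conjecture, Linnik's ergodic method}
\maketitle

\section{Introduction and statement of results}

Let $S^2\subset\mathbb{R}^3$ be the unit sphere, with normalized surface measure $\lambda$. Write $\Omega_q$ for the set of rational points of $S^2$ whose coordinates have least common denominator $q$. This set is empty for even $q$, while for odd $q$ it is classical that
$$
\#\Omega_q=6q\kappa(q),\qquad \kappa(q):=\prod_{p\mid q}\Big(1-\frac{\chi_4(p)}{p}\Big),
$$
where $\chi_4$ is the non-principal character modulo $4$. For $0\le r\le 2$ the cap $B(x,r)=\{\xi\in S^2:|\xi-x|<r\}$ has measure $r^2/4$. Given $\psi:\mathbb{N}\to[0,2]$, put
$$
\mathcal{N}(\xi,Q)=\sum_{q\le Q}\#\{x\in\Omega_q:|\xi-x|<\psi(q)\},\qquad
\Psi(Q)=\frac32\sum_{\substack{q\le Q\\ q\text{ odd}}}q\kappa(q)\psi(q)^2 ,
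$$
so that $\Psi(Q)$ is the mean of $\mathcal{N}(\cdot,Q)$. Let $W(\psi)$ be the set of $\xi$ for which $\mathcal{N}(\xi,Q)\to\infty$. If $\Psi$ is bounded, then $W(\psi)$ is a null set. The question is whether $W(\psi)$ has full measure in all other cases.

On the real line this is the question of Duffin and Schaeffer \cite{ds}. It was answered under successively weaker extra divergence hypotheses by Haynes, Pollington and Velani \cite{hpv}, by Beresnevich, Harman, Haynes and Velani \cite{bhhv}, and by Aistleitner, Lachmann, Munsch, Technau and Zafeiropoulos \cite{almtz}. Koukoulopoulos and Maynard \cite{km} settled it in full, and asymptotic formulas followed in \cite{abh,kmy}.

On the sphere the theory has remained at the earlier stage. Kleinbock and Merrill \cite{klm} proved the analogue of Khintchine's theorem: if $q\psi(q)$ is non-increasing, then $\lambda(W(\psi))=1$ exactly when $\sum q\psi(q)^2=\infty$. See \cite{fkms} for other quadrics, and \cite{ag,ou,ky} for counting results with monotonic $\psi$. The general theorems of Ghosh, Gorodnik and Nevo \cite{ggn} need a large amount of extra divergence, namely $\sum\#\Omega_q\,\psi(q)^a=\infty$ for a sufficiently large exponent $a>4$. For a single denominator, Burrin and Gr\"obner \cite{bg} bounded the variance with a loss of $q^{\eps}$. The methods used on the line do not carry over, since they rest on the fact that the fractions with a given denominator form a group. We show that neither regularity nor extra divergence is needed.

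\begin{thm}\label{th1}
Let $\psi:\mathbb{N}\to[0,2]$ be any function for which
$$
\sum_{q\text{ odd}}q\,\kappa(q)\,\psi(q)^2=\infty .
$$
Then $\lambda(W(\psi))=1$. Moreover, for every $C>0$ and almost every $\xi\in S^2$,
$$
\mathcal{N}(\xi,Q)=\Psi(Q)+O\Big(\frac{\Psi(Q)}{(\log\Psi(Q))^{C}}\Big)\qquad\text{as }Q\to\infty .
$$
\end{thm}

The factor $\kappa(q)$ takes the place of $\varphi(q)/q$. It takes arbitrarily small and arbitrarily large values, so the condition of Kleinbock and Merrill is neither sufficient nor necessary for general $\psi$, even if $\psi$ is supported on odd numbers. The analogue of Theorem \ref{th1} on the unit circle is false: take $\psi(p)=1/p$ on the norms of the split Gaussian primes in a thin sector, and $\psi=0$ elsewhere.

The mass transference principle \cite{mtp} turns Theorem \ref{th1} into a statement on Hausdorff measures. If $\psi(q)\to0$ and $0<s<2$, then $\mathcal{H}^s(W(\psi))$ is zero or infinite according as $\sum\#\Omega_q\,\psi(q)^s$ converges or diverges.

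\section{Proof of Theorem \ref{th1}}

We first bound the overlaps of the caps up to a constant factor, and then turn this bound into an asymptotic formula. The section closes with a comparison with earlier work. We write $\tau$ for the divisor function, $\omega$ for the number of distinct prime factors, $\mu$ for the M\"obius function and $c_f$ for Ramanujan's sum. We put $\rho(n)=\sum_{d\mid n}\chi_4(d)$, so that $4\rho(n)$ Gaussian integers have norm $n$. Logarithms in error terms are taken to be at least $1$.

Let $\Lambda=\{z+wj:z,w\in\Z[i]\}$ be the ring of integer quaternions, and identify $\mathbb{R}^3$ with the pure quaternions. The norm of $a$ is $|a|^2$, and $a\in\Lambda$ is \emph{primitive} if no rational prime divides it. For odd $q$ let $\cA_q$ be the set of $a=z+wj$ of norm $q$ with $z,w$ coprime in $\Z[i]$, and put
$$
x(a)=a^{-1}ia=\frac{(|z|^2-|w|^2)\,i+2i\bar zw\,j}{|z|^2+|w|^2}.
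$$
We use three classical facts; see \cite{pall} for the second.
\begin{itemize}
\item[(Q1)] Exactly one of the three numerators of a point of $\Omega_q$ is odd. The map $a\mapsto x(a)$ sends $\cA_q$ four-to-one onto the points for which it is the first. Hence $\#\cA_q=8q\kappa(q)$.
\item[(Q2)] A primitive quaternion of odd norm $nn'$ is a product of quaternions of norms $n$ and $n'$, uniquely up to moving one of the $8$ units between the factors.
\item[(Q3)] For odd $p$ we have $\Lambda\otimes\Z_p\cong M_2(\Z_p)$, and the norm becomes the determinant. A quaternion $a$ of odd norm is determined, up to a unit on the right, by the lattices $a\Z_p^2$. If $a$ is primitive and $p$ divides its norm, the image of $a$ modulo $p$ is a line $L_p(a)$. For $p\equiv1\pmod 4$ we choose the isomorphism so that $\Z[i]$ is diagonal. Then $z,w$ have a common prime factor above $p$ exactly when $L_p(a)$ is a coordinate axis.
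\end{itemize}

Until the last step $\psi$ has finite support, contained in the odd numbers. For $a\in\cA_q$ put $B_a=B(x(a),\psi(q))$, and let
$$
N=\sum_q\sum_{a\in\cA_q}\one_{B_a},\qquad M=\int N\,d\lambda=2\sum_q q\kappa(q)\psi(q)^2 .
$$
Our aim is to show that for every positive integer $k$, uniformly in $\psi$,
\begin{equation}\label{var}
\|N-M\|_2\ll_k 1+M(\log M)^{-k/2}.
\end{equation}

Suppose that all prime factors of $n$ are $\equiv1\pmod4$. Let $\Gamma_n$ be the set of primitive $\gamma\equiv1\pmod{2\Lambda}$ of norm $n$, taken up to sign. By (Q2), a primitive quaternion whose norm is an odd multiple of $n$ has a unique right divisor in $\Gamma_n$. By (Q3) and Jacobi's four-square formula, the lattices $\gamma\Z_p^2$ identify $\Gamma_n$ with $\mathbb{P}^1(\Z/n\Z)$. Put $U_\gamma\phi(\xi)=\phi(\gamma\xi\gamma^{-1})$ and $T_n=\sum_{\gamma\in\Gamma_n}U_\gamma$. The following is a theorem of Lubotzky, Phillips and Sarnak \cite{lps}.

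\begin{lemma}\label{lps}
For a prime $p\equiv1\pmod 4$, the self-adjoint operator $T_p$ has norm at most $2\sqrt p$ on the space $L^2_0(S^2)$ of functions with mean zero.
\end{lemma}

Define polynomials by $V_{-2}=V_{-1}=0$, $V_0=1$ and $V_{l+1}(t)=tV_l(t)-pV_{l-1}(t)$ for $l\ge0$. Then $|V_l|\le(l+1)p^{l/2}$ on $[-2\sqrt p,2\sqrt p]$. By (Q2), $T_n$ is multiplicative in $n$, and $\Gamma_{p^l}$ consists of the reduced words of length $l$ in $\Gamma_p$, so that $T_{p^l}=(V_l-V_{l-2})(T_p)$. Thus
\begin{equation}\label{hecke}
\|T_n\|\le 2^{\omega(n)}\tau(n)\sqrt n\qquad\text{on }L^2_0(S^2).
\end{equation}

For $a\in\cA_q$ and $b\in\cA_s$ we always write
$$
a\bar b=e(u+vj),\qquad e\in\mathbb{N},\quad u+vj\text{ primitive}.
$$
Then $e^2(|u|^2+|v|^2)=qs$, and the scalar product of $x(a)$ and $x(b)$ is $e^2(|u|^2-|v|^2)/qs$. Hence
\begin{equation}\label{dist}
|x(a)-x(b)|^2=\frac{4e^2|v|^2}{qs}.
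\end{equation}
The next lemma is our overlap estimate. Put $\theta=1/8000$.

\begin{lemma}\label{overlap}
Let $\zeta\in\Z[i]$ be coprime to $\bar\zeta$, and let $m=|\zeta|^2$. Assume that $(q,m)=1$ and $\psi(q)\ge q^{-5/4}$ on the support of $\psi$. Then, with an absolute implied constant,
$$
\sum_{a,b:\ \zeta\mid v}\lambda(B_a\cap B_b)\ll\frac{M^2}{m}+m\big(M+M^{2-2\theta}\big).
$$
\end{lemma}

It rests on three further lemmas. The first reduces the count of pairs to values of $\rho$, the second replaces $\rho$ by a short sum of Ramanujan sums, and the third disposes of the large moduli in that sum. Let $\eps$ be the reciprocal of a sufficiently large integer. Implied constants may depend on $\eps$, except that those in exponents $O(\eps)$ are absolute.

\begin{lemma}\label{pairs}
We have $e\mid(q,s)$. Put $q'=q/e$ and $s'=s/e$, and let $\omega_p\in\{0,1,2\}$ count how many of $q',s'$ are divisible by $p$. For given $q,s,e$ and $v$ with $0<|v|^2<q's'$, the number of pairs $(a,b)$ is at most
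$$
32\,e\prod_{p\mid e}\Big(1+\frac1p\Big)\cdot\rho(q's'-|v|^2)\prod_{\substack{p\equiv1\ (4)\\ p\mid v\bar v}}\Big(1-\frac{\omega_p}{2}\Big).
$$
\end{lemma}

\begin{lemma}\label{majorant}
Let $X\ge2$ and $Y=X^{\eps/40}$. There is a non-negative function
$$
\nu(n)=\sum_{f\le Y}\hat\nu(f)c_f(n),\qquad \hat\nu(f)\ll f^{-1+\eps},
$$
such that $\rho(n)\le\nu(n)$ for $1\le n\le X$, and with the following property. Let $n$ be a random element of $\hat\Z=\prod_p\Z_p$ with independent components. Assume that $g(p):=\Prob(p\mid n)\le1/2$ and $\Prob(p^k\mid n)\le4(k+1)p^{-k}$ for all $p$ and $k$. Then
$$
\E\,\nu(n)\ll\exp\Big(\sum_{p\le X}\chi_4(p)g(p)\Big).
$$
\end{lemma}

\begin{lemma}\label{trilinear}
Let $A\subset[1,Q_1]$ and $B\subset[1,Q_2]$ be non-empty sets of integers, and put
\begin{equation}\label{dens}
X=Q_1Q_2,\qquad\delta=\frac{\#A\,\#B}{X},\qquad\Delta=\frac1X\sum_{q\in A}\sum_{s\in B}\kappa(q)\kappa(s).
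\end{equation}
Let $H\ge1$, $1\le Y\le\min(Q_1,Q_2)^{\eps}$ and $|\vartheta(h)|\le4\tau(h)$. Define
$$
E(F)=\sum_{F<f\le Y}f^{-1+\eps}\Big|\sum_{q\in A}\sum_{s\in B}\sum_{1\le h\le H}\vartheta(h)c_f(qs-h)\Big|.
$$
Then
$$
E(0)\ll XH^{1+O(\eps)}\delta^{1-O(\eps)},\qquad
E(H^{1/10})\ll XH^{-1/100}\big(H\delta^{1-O(\eps)}+\Delta^{1/2}\big).
$$
\end{lemma}

We often use that $\varphi(q)/q\le\kappa(q)\le q/\varphi(q)$, and that every fixed power of $q/\varphi(q)$ has bounded mean. Together with H\"older's inequality this gives
\begin{equation}\label{dD}
\Delta\ll1,\qquad\delta\ll\Delta^{1-\eps}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{pairs}]
Since $\bar a\cdot a\bar b=q\bar b$ and $a\bar b\cdot b=sa$, the number $e$ divides $q$ and $s$. First fix $u$ as well. Let $p^k\,\|\,q$ with $k\ge1$, let $p^t\,\|\,e$, and let $\mathbf{x}$ be a column of $u+vj\in M_2(\Z_p)$ which is non-zero modulo $p$. The lattice $a\Z_p^2$ has cyclic quotient of order $p^k$, so it corresponds to a point of $\mathbb{P}^1(\Z/p^k\Z)$. As it contains $p^t\mathbf{x}$, this point agrees with $\mathbf{x}$ modulo $p^{k-t}$. This leaves $p^t$ choices if $t<k$, and $p^t(1+1/p)$ choices if $t=k$. So there are at most $8e\prod_{p\mid e}(1+1/p)$ choices for $a$, and $a$ determines $b$.

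It remains to count the $u$, which have norm $n=q's'-|v|^2$. If $p\mid q'$, we have just seen that $L_p(u+vj)=L_p(a)$, so $u$ and $v$ have no common prime factor above $p$. By symmetry the same holds for $\bar u$ and $v$ if $p\mid s'$. Now let $p=\pi\bar\pi$ divide $q's'$, and let $\pi\mid v$. Then $p^l\,\|\,n$ with $l\ge1$, and the part of $u$ above $p$ is one of the $l+1$ numbers $\pi^t\bar\pi^{\,l-t}$. If $p\mid q'$ we need $t=0$, and if $p\mid s'$ we need $t=l$. Hence a proportion at most $1-\omega_p/2$ of these choices survives.
\end{proof}

\begin{proof}[Proof of Lemma \ref{majorant}]
Put $R=Y^{1/3}$, $z_0=R^{1/8}$ and $\sigma(z)=\min(\eps/10,\,240/(\eps\log z))$. Let $n_z$ be the part of $n$ composed of primes less than $z$, and let $P^+(d)$ be the largest prime factor of $d$. We use the Brun--Hooley weight
$$
\beta(n;z,d)=\prod_{l\ge1}\binom{k_l-1}{2l},\qquad k_l=\#\big\{p\mid n:\ p\nmid d,\ z^{2^{-l}}\le p<z^{2^{1-l}}\big\}.
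$$
The $l$-th factor equals $\sum_{t\le2l}(-1)^t\binom{k_l}{t}$. It is non-negative, it equals $1$ if $k_l=0$, and it is at most $\one_{k_l=0}+\binom{k_l}{2l+1}\le2^{k_l}$. In particular $\beta$ is a linear combination of the functions $\one_{d'\mid n}$ with $d'\le z^8$. For a large constant $C_0$ define $\nu$ by
$$
\frac{\nu(n)}{C_0}=\sum_{\substack{d\mid n,\ d\le R\\ P^+(d)<z_0}}\rho(d)\beta(n;z_0,d)
+\sum_{\substack{z<z_0\\ z\text{ prime}}}\ \sum_{\substack{d\mid n,\ d\le Rz\\ P^+(d)=z}}\frac{d^{\sigma(z)}}{R^{\sigma(z)/2}}\,\rho(d_z)\beta(n;z,d).
$$
This is a combination of the functions $\one_{d\mid n}=d^{-1}\sum_{f\mid d}c_f(n)$ with $d\le Y$, so it has an expansion of the stated shape.

Let $1\le n\le X$. If $n_{z_0}\le R$, the term $d=n_{z_0}$ of the first sum is $\gg\rho(n)$, because $n/d$ has $O(1)$ prime factors. Otherwise multiply the prime factors of $n$, in increasing order and with multiplicity, until the product $d$ exceeds $R$. Put $z=P^+(d)$. Then $z<z_0$, $d\le Rz$, $d_z=n_z$ and $\beta(n;z,d)=1$. Also
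$$
\rho(n/n_z)\le\tau(n/n_z)\ll\min\big(R^{\eps/20},\,2^{\log X/\log z}\big)\le R^{\sigma(z)/2}\le d^{\sigma(z)}R^{-\sigma(z)/2}.
$$
Hence $\rho(n)\le\nu(n)$.

We bound the mean under a weaker hypothesis. Let $f\ge1$, assume $g(p)\le1/2$ only for $p\nmid f$, and assume $\Prob(p^k\mid n)\le4(k+1)(p^k,f)p^{-k}$. We claim that
\begin{equation}\label{mean}
\E\,\nu(n)\ll f^{\eps/2}\exp\Big(\sum_{p\le X,\ p\nmid f}\chi_4(p)g(p)\Big).
\end{equation}
In each range of primes occurring in $\beta$, the sum of $g(p)$ over $p\nmid f$ is at most an absolute constant $K$. If the $l$-th range contains no prime factor of $f$, the mean of the $l$-th factor is therefore at most
$$
\prod(1-g(p))+\frac{K^{2l+1}}{(2l+1)!}\le\Big(1+\frac{4^KK^{2l+1}}{(2l+1)!}\Big)\prod(1-g(p)),
$$
the products being over the primes $p\nmid d$ in that range. For the other ranges we use the bound $2^{k_l}$. Thus
$$
\E\,\beta(n;z,d)\ll\exp(O(\omega(f)))\prod_{p<z,\ p\nmid df}(1-g(p)).
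$$
Moreover $\beta(n;z,d)$ is independent of the event $d\mid n$. We drop the restriction on the size of $d$, and the sum over $d$ becomes an Euler product. With $\sigma=\sigma(z)$, the factor at a prime $p<z$ with $p\nmid f$ is
$$
1-g(p)+\sum_{k\ge1}\rho(p^k)p^{k\sigma}\,\Prob(p^k\mid n)=1+\chi_4(p)g(p)+O\Big(\frac{\sigma\log p}{p}+p^{-3/2}\Big).
$$
The factor at $z$ is $O(1/z)$ if $z\nmid f$, and the factor at a prime with $p^t\,\|\,f$, $t\ge1$, is $O(t^3p^{t\eps/10})$. So the term belonging to $z$ is at most the exponential in \eqref{mean} times
$$
O\Big(f^{\eps/4}\,\frac{(z,f)}{z}\,R^{-\sigma(z)/2}\Big(\frac{\log X}{\log z}\Big)^{8}\Big).
$$
For all but $O(1)$ primes $z$ we have $R^{-\sigma(z)/2}=\exp(-\log X/\log z)$, and for the others it is a fixed negative power of $X$. Hence the sum over $z$ is $O(f^{\eps/2})$. The first sum in $\nu$ is treated in the same way with $\sigma=0$. This proves \eqref{mean}.

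The case $f=1$ is the last assertion of the lemma. Finally, let $n$ be uniformly distributed in $\hat\Z$. By orthogonality, and by \eqref{mean} applied to $dn$,
\[
\hat\nu(f)=\frac{\E\,\nu(n)c_f(n)}{\varphi(f)}=\frac1{\varphi(f)}\sum_{d\mid f}\mu(f/d)\,\E\,\nu(dn)\ll f^{-1+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{trilinear}]
Write $\E_q$ and $\E_s$ for averages over $A$ and $B$. Let $\alpha(k)$ and $\beta(k)$ be the proportions of multiples of $k$ in these sets. For every integer $q_0$ and $1\le Z\le2Q_1^\eps$ we have
\begin{equation}\label{divisor}
\E_q\,\#\{d\le Z:d\mid q-q_0\}\ll(Z/\delta)^{\eps},
\end{equation}
and similarly for $B$. Indeed, with $k=1/\eps$, the sum of the $k$-th powers of this count over all $q\le Q_1$ is $\ll Q_1\sum_{n\le Z^k}\tau(n)^k/n\ll Q_1Z$, and H\"older's inequality applies.

Let $G(n,\chi)=\sum_{y\bmod f}\chi(y)\exp(2\pi iyn/f)$. For all integers $n,h$,
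$$
c_f(n-h)=\frac1{\varphi(f)}\sum_{\chi\bmod f}G(n,\chi)\overline{G(h,\chi)}.
$$
If $\chi$ is induced by a primitive character $\chi^*$ modulo $d$ and $f=dt$, then by \cite[Lemma 3.1.3]{miyake}
$$
G(n,\chi)=G(1,\chi^*)\sum_{k\mid(n,t)}k\,\mu(t/k)\,\chi^*(t/k)\,\overline{\chi^*}(n/k),
$$
where $G(1,\chi^*)$ is the Gauss sum modulo $d$, of absolute value $\sqrt d$. We write the condition $k\mid qs$ as $k=k_1k_2$, $(q,k)=k_1$, $k_2\mid s$. We then split into dyadic ranges $D\le d<2D$ and $T\le t<2T$, with $F/4<DT\le Y$. Such a range contributes $\ll XH\delta\,S(D,T)$ to $E(F)$, where
$$
S(D,T)=\frac{(DT)^{2\eps}}{DT^2}\sum_{t<2T}\ \sum_{k_1k_2\mid t}\ \sum_{l\mid t}k_1k_2\sum_\chi|\mathsf A(\chi)\mathsf B(\chi)\mathsf C(\chi)|.
$$
Here $\chi$ runs over the primitive characters with conductor in $[D,2D)$, and
$$
\mathsf A(\chi)=\E_q\,\one_{(q,k_1k_2)=k_1}\,\bar\chi(q/k_1),\qquad
\mathsf B(\chi)=\E_s\,\one_{k_2\mid s}\,\bar\chi(s/k_2),
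$$
$$
\mathsf C(\chi)=\frac lH\sum_{h\le H/l}\vartheta(lh)\chi(h).
$$

The large sieve \cite[Theorem 7.13]{ik} states that $\sum_\chi|\sum_{n\le L}a_n\chi(n)|^2\ll(L+D^2)\sum|a_n|^2$. Applied to $\mathsf C^2$ it gives the second of the bounds
\begin{equation}\label{C}
\mathsf C(\chi)\ll H^\eps,\qquad\sum_\chi|\mathsf C(\chi)|^4\ll H^{O(\eps)}(1+DT/H)^2 .
\end{equation}
Since $n/\varphi(n)\ll\sum_{k\mid n}1/k$, the dual form of the large sieve gives
$$
\sum_{n\le L}\frac n{\varphi(n)}\Big|\sum_\chi b_\chi\chi(n)\Big|^2\ll\sum_{k\le L}\frac1k\Big(\frac Lk+D^2\Big)\sum_\chi|b_\chi|^2\ll(L+D^2\log L)\sum_\chi|b_\chi|^2 .
$$
We dualize back and take $L=Q_1/k_1$, for which $D^2\log L\ll L$. The result is
\begin{equation}\label{A1}
\sum_\chi|\mathsf A(\chi)|^2\ll k_1^{-1+\eps}\frac{Q_1}{(\#A)^2}\sum_{q\in A}\kappa(q).
\end{equation}
Alternatively, we may include the imprimitive characters and use orthogonality. By \eqref{divisor},
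\begin{equation}\label{A2}
\sum_\chi|\mathsf A(\chi)|^2\le2D\,\E_{q_0}\one_{k_1\mid q_0}\,\E_q\,\#\{d<2D:d\mid q-q_0\}\ll D\alpha(k_1)(D/\delta)^\eps .
\end{equation}
The same estimates hold for $\mathsf B$. They lead to three bounds:
\begin{align}
S(D,T)&\ll(DTH)^{O(\eps)}D^{-1}T^{-1/2}\Delta^{1/2}\delta^{-1},\label{S1}\\
S(D,T)&\ll(DTH/\delta)^{O(\eps)}T^{-1/2},\label{S2}\\
S(D,T)&\ll(DTH/\delta)^{O(\eps)}D^{-1/4}(1+DT/H)^{1/2}.\label{S3}
\end{align}
The first follows from the Cauchy--Schwarz inequality and \eqref{A1}. For the second we use \eqref{A2} instead. Each product $k_1k_2$ divides at most $2T/k_1k_2$ values of $t$, and \eqref{divisor} with $q_0=0$ gives
$$
\sum_{k_1k_2<2T}\sqrt{\alpha(k_1)\beta(k_2)}\ll T^{1/2}(T/\delta)^{O(\eps)}.
$$
For the third we use H\"older's inequality with exponents $2,4,4$, together with $|\mathsf B|^4\le|\mathsf B|^2$, \eqref{A2} and \eqref{C}.

To estimate $E(0)$ we apply \eqref{S2} for $D\le1/\delta$ and \eqref{S1} for $D>1/\delta$. For $E(H^{1/10})$ there are three cases. The ranges with $D>H^{11/10}$ contribute $\ll XH^{-1/10+O(\eps)}\Delta^{1/2}$ by \eqref{S1}. Among the others, those with $T>H^{1/20}$ contribute $\ll XH^{1-1/40+O(\eps)}\delta^{1-O(\eps)}$ by \eqref{S2}. In the remaining ranges $T\le H^{1/20}$ and $H^{1/20}/4<D\le H^{11/10}$, so they contribute $\ll XH^{1-1/80+O(\eps)}\delta^{1-O(\eps)}$ by \eqref{S3}.
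\end{proof}

\begin{proof}[Proof of Lemma \ref{overlap}]
If $uv=0$ then $x(a)=\pm x(b)$, and these pairs contribute at most $8M$. For the rest, divide the support of $\psi$ into blocks $\{Q/2<q\le Q:\ r/2<\psi(q)\le r\}$, where $Q$ and $r$ are powers of $2$. Let $A$ and $B$ be non-empty blocks with parameters $(Q_1,r_1)$ and $(Q_2,r_2)$. By symmetry we may assume $r_2\le r_1$. We use the notation \eqref{dens} and put $H=Xr_1^2$. If $B_a$ meets $B_b$, then $e^2|v|^2\le H$ by \eqref{dist}. Let $Z$ be the number of pairs $(a,b)$ with $q\in A$, $s\in B$, $uv\ne0$, $\zeta\mid v$ and $e^2|v|^2\le H$. Then $Z=0$ unless $H\ge1$ and $X\ge2$. In that case we shall prove
\begin{equation}\label{Z}
Z\ll\frac{XH\Delta}{m}+mXH^{-4\theta}\big(H\Delta^{1-\theta}+\Delta^{1/2}\big).
\end{equation}

This implies the lemma. Indeed, let $M_A$ and $M_B$ be the contributions of the two blocks to $M$. Then $M_AM_B\asymp\Delta H^2(r_2/r_1)^2$, so the overlaps of the two blocks have total measure at most
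$$
r_2^2Z\ll\frac{M_AM_B}m+m\Big(\frac{r_2}{r_1H}\Big)^{2\theta}\Big((M_AM_B)^{1-\theta}+(M_AM_B)^{1/2}\Big).
$$
Either block, together with the two powers of two $H\ge1$ and $r_1/r_2\ge1$, determines the other block. Using $2xy\le x^2+y^2$, we see that the last term sums to $\ll m\sum_A(M_A^{2-2\theta}+M_A)\le m(M^{2-2\theta}+M)$.

We call a quantity \emph{negligible} if it is bounded by the second term of \eqref{Z}. By \eqref{dD} this holds for everything of size $O(mXH^{1-1/1000+O(\eps)}\delta^{1-O(\eps)})$. Take $\nu$ and $Y$ from Lemma \ref{majorant}. If $H<Y^{20}$, then $r_1\ge Q_l^{-5/4}$ gives $Q_l\ge(X/H)^{2/5}$ for $l=1,2$. Consequently
\begin{equation}\label{long}
\max\big(Y,\sqrt H\big)\le X^{\eps/4}\le\big(\min(Q_1,Q_2)/\sqrt H\big)^{\eps}\qquad\text{if }H<Y^{20}.
\end{equation}
In this case Lemma \ref{trilinear} and \eqref{divisor} apply, for each $e\le\sqrt H$, to the sets $A_e=\{q':eq'\in A\}\subset[1,Q_1/e]$ and $B_e=\{s':es'\in B\}\subset[1,Q_2/e]$, and to their subsets.

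\emph{Large $e$.} Let $H^{1/1000}<e\le\sqrt H$. We use Lemma \ref{pairs} without its last product, and we ignore the condition $\zeta\mid v$. If $H\ge Y^{20}$, the divisor bound shows that each pair $(q,s)$ contributes $\ll H^{1-1/1000+\eps}$, which is negligible in total. If $H<Y^{20}$, we replace $\rho$ by $\nu$ and apply the bound for $E(0)$ to $A_e$ and $B_e$. With $\alpha,\beta$ as in the previous proof, a single $e$ contributes
$$
\ll e^{-1}XH^{1+O(\eps)}\delta^{1-O(\eps)}\sqrt{\alpha(e)\beta(e)}.
$$
The sum over $e$ is negligible by \eqref{divisor} and \eqref{long}.

\emph{Small $e$: error terms.} Let $e\le H^{1/1000}$, and put $H_e=H/e^2$, $F=H_e^{1/10}$ and $y=\eps\log H$. For $q'\in A_e$ and $s'\in B_e$ define
$$
n(v)=q's'-|v|^2,\qquad w(v)=\one_{\zeta\mid v}\prod_{\substack{p\le y,\ p\equiv1\ (4)\\ p\mid v\bar v}}\Big(1-\frac{\omega_p}2\Big).
$$
By Lemma \ref{pairs}, the triple $(e,q',s')$ contributes
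\begin{equation}\label{triple}
\ll e\prod_{p\mid e}\Big(1+\frac1p\Big)\sum_{f\le Y}\hat\nu(f)\sum_{0<|v|^2\le H_e}w(v)c_f(n(v)).
\end{equation}
We claim that the double sum may be replaced by $\pi H_e\,\E\,w(v)\nu(n(v))$, where $v$ is uniformly distributed in $\Z[i]\otimes\hat\Z$. The weights in front of it add up to at most $H^{3/1000}$ as $e$ varies. There are three errors.

First, let $f\le F$. The summand is at most $f$ in absolute value, and it is periodic modulo an integer of size $O(fmH^{2\eps})$. So the inner sum is $\pi H_e\,\E\,wc_f(n)+O(f^2mH^{2\eps}\sqrt{H_e})$. Summed over $f\le F$, the error is $\ll mH^{4/5+2\eps}$ for each pair $(q',s')$, which is negligible in total. If $H\ge Y^{20}$ then $F\ge Y$, and the claim is proved. So assume that $H<Y^{20}$.

Second, consider the terms $f>F$ of \eqref{triple}. Split $A_e$ and $B_e$ into $O(H^{2\eps})$ classes according to which primes $p\le y$ divide their elements. On each pair of classes $w$ is a fixed function, and we apply Lemma \ref{trilinear} with $\vartheta(h)=\sum_{|v|^2=h}w(v)$. Since $\kappa(q')\le e\kappa(eq')$, the sum over $q'$ and $s'$ is
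$$
\ll XH^{O(\eps)}H_e^{-1/100}\big(H\delta^{1-O(\eps)}+\Delta^{1/2}\big),
$$
which is again negligible in total.

Third, we have to add the terms $\pi H_e\hat\nu(f)\,\E\,wc_f(n)$ with $f>F$. The expectation is a product over primes. Let $p$ be odd, $p^k\,\|\,f$ and $p\nmid t$. By the evaluation of quadratic Gauss sums, the mean of $\exp(2\pi it|v|^2/p^k)$ is $\chi_4(p)^kp^{-k}$. If $p\equiv1\pmod4$ and $\eta\in\Z[i]$ has norm $p^l$, then inserting the factor $\one_{\eta\mid v}$ changes this mean to $p^{-\max(k,l)}$. Both values are independent of $t$. The factor of $w$ at $p$ is a combination of such indicators, with coefficients of total absolute value at most $4$. So the local factor has absolute value at most $4p^{-k}|c_{p^k}(q's')|$. The local factor at $2^k$ vanishes for $k\ge3$, because $q's'$ is odd and odd norms are equidistributed in $1+4\Z_2$. Thus $\E\,wc_f(n)\ll f^{-1+\eps}(f,q's')$, and the terms with $D\le f<2D$ contribute
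$$
\ll H_eD^{-1+2\eps}\,\#\{d<2D:d\mid q'\}\,\#\{d<2D:d\mid s'\}.
$$
By \eqref{divisor}, the sum over $q'$, $s'$ and dyadic $D>F/2$ is $\ll XHF^{-1+O(\eps)}\delta^{1-O(\eps)}$. This is negligible in total, and the claim follows.

\emph{Small $e$: the main term.} We apply Lemma \ref{majorant} to $n(v)$, where $v$ now has the density $w/\E w$. For uniform $v$, a congruence $|v|^2\equiv h\pmod{p^k}$ has probability at most $2(k+1)p^{-k}$, and at most $1/2$ if $k=1$. At a prime $p\nmid m$ the new density is at most $2$, and it does not increase $g(p)$. At a prime $p\mid m$ we have $p\nmid n(v)$. So the hypotheses of the lemma hold.

The primes dividing $m$ contribute $1/m$ to $\E w$. For the other primes the local factor $\E w_p$ and the probability $g(p)$ are as follows, up to $O(p^{-2})$.
\begin{center}
\begin{tabular}{l|c|c}
 & $\E w_p$ & $g(p)$\\ \hline
$p\nmid q's'$ & $1$ & $1/p$\\
$p\mid q's'$, $p\equiv3\ (4)$ & $1$ & $0$\\
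$p\mid q's'$, $p\equiv1\ (4)$, $p\le y$ & $1-\omega_p/p$ & $(2-\omega_p)/p$\\
$p\mid q's'$, $p\equiv1\ (4)$, $p>y$ & $1$ & $2/p$
\end{tabular}
\end{center}
Since $\sum_p\chi_4(p)/p$ converges, it follows that
$$
\E\,w\nu(n)\ll\frac{J(q)J(s)}m\,\kappa(q')\kappa(s')\prod_{p\mid(q',s')}\Big(1-\frac1p\Big),\qquad J(q):=\prod_{\substack{p\mid q\\ p>y}}\Big(1+\frac4p\Big).
$$
We insert this in \eqref{triple} and extend the sum to all $e\mid(q,s)$. We have
$$
\sum_{e\mid(q,s)}\frac1e\prod_{p\mid e}\Big(1+\frac1p\Big)\kappa\Big(\frac qe\Big)\kappa\Big(\frac se\Big)\prod_{p\mid(q,s)/e}\Big(1-\frac1p\Big)\ll\kappa(q)\kappa(s),
$$
because the Euler factor at $p\mid(q,s)$ is $\kappa(p)^2(1-1/p)+1/p+O(p^{-2})=\kappa(p)^2+O(p^{-2})$. Hence the main terms add up to
\begin{equation}\label{main}
\ll\frac Hm\sum_{q\in A}\kappa(q)J(q)\sum_{s\in B}\kappa(s)J(s).
\end{equation}
Finally, $\sum_{q\le Q_1}J(q)^y\le Q_1\prod_{p>y}(1+O(y/p^2))\ll Q_1$. So at most $O(Q_1H^{-1/\eps})$ integers $q\le Q_1$ satisfy $J(q)>\exp(\eps^{-2})$. All fixed moments of $\kappa J$ are bounded, so by H\"older's inequality these $q$ contribute $\ll Q_1(\#A/Q_1)^{1-2\eps}H^{-1}$ to the first sum in \eqref{main}, while the whole sum is $\ll Q_1(\#A/Q_1)^{1-2\eps}$. The same holds for $B$. Therefore \eqref{main} is $O(XH\Delta/m)$ plus a negligible quantity. This proves \eqref{Z}.
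\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{th1}]
Consider first the $q\in(Q/2,Q]$ with $\psi(q)<q^{-5/4}$. By \eqref{dist}, distinct centres are at least $2/Q$ apart, so each point of $S^2$ lies in $O(1)$ of the corresponding caps. Their total measure is $O(Q^{-1/2})$. Summing over dyadic $Q$, we see that all such $q$ together contribute $O(1)$ to $\|N\|_2$ and to $M$. Lemma \ref{overlap} with $\zeta=1$ now gives, for every $\psi$,
\begin{equation}\label{apriori}
\|N\|_2\ll1+M .
\end{equation}

We turn to \eqref{var}, where we may assume that $M$ is large. Implied constants may now depend on $k$. Let $P$ be the product of the first $k$ primes $\equiv1\pmod4$. Suppose for the moment that $\psi$ is supported on integers coprime to $P$. As we have seen, we may also assume $\psi(q)\ge q^{-5/4}$ on the support. Let $m=P^\ell$ be the largest power of $P$ not exceeding $M^\theta$. Choose $\zeta\in\Z[i]$ of norm $m$ and coprime to $\bar\zeta$, and for each $d\mid m$ choose a divisor $\zeta_d$ of $\zeta$ of norm $d$, with $\zeta_m=\zeta$.

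For $a\in\cA_q$ the quaternion $\zeta_da$ is primitive, so we can write
$$
\zeta_da=a_d\gamma_d,\qquad\gamma_d\in\Gamma_d .
$$
By (Q3) we have $a_d\in\cA_q$, and clearly $x(a_d)=\gamma_dx(a)\gamma_d^{-1}$. The identity $\bar\zeta_da_d=a\bar\gamma_d$ and (Q2) show that $a\mapsto a_d$ is a permutation of $\cA_q/\{\pm1\}$. Moreover $\gamma_d$ is the right divisor of $\gamma_m$ in $\Gamma_d$, so it depends only on $\gamma_m$. For $\gamma\in\Gamma_m$ let $N_\gamma$ be the sum of $\one_{B_a}$ over all $a$ with $\gamma_m=\gamma$. Let $\phi\in L^2_0(S^2)$ be real with $\|\phi\|_2=1$. For each $d\mid m$ we get
$$
\langle N,\phi\rangle=\sum_a\langle\one_{B_{a_d}},\phi\rangle=\sum_{\gamma\in\Gamma_m}\langle N_\gamma,U_{\gamma_d}\phi\rangle .
$$
Summing over $d$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{cs}
\tau(m)^2\langle N,\phi\rangle^2\le\Big(\sum_\gamma\|N_\gamma\|_2^2\Big)\Big(\sum_{d,d'\mid m}\sum_\gamma\langle U_{\gamma_d\gamma_{d'}^{-1}}\phi,\phi\rangle\Big).
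\end{equation}

If $a$ and $b$ give the same $\gamma$, then $m\,a_m\bar b_m=\zeta a\bar b\bar\zeta=e(mu+\zeta^2vj)$, and so $\bar\zeta\mid v$. By Lemma \ref{overlap} and the choice of $m$, the first factor in \eqref{cs} is $\ll M^2/m$.

In the second factor write $d=d_0d_1$ and $d'=d_0d_2$ with $(d_1,d_2)=1$. Define $\sigma\in\Gamma_{d_1d_2}$ by $\gamma_{d_0d_1d_2}=\sigma\gamma_{d_0}$. For a primitive quaternion, the number of elements of $\Gamma_n$ by which it can be multiplied on a given side without losing primitivity depends only on its norm and on $n$; this follows from $\Gamma_n\cong\mathbb{P}^1(\Z/n\Z)$. Hence $\sigma$ is equidistributed in $\Gamma_{d_1d_2}$ as $\gamma$ runs through $\Gamma_m$. Let $\sigma_1,\sigma_2$ be the right divisors of $\sigma$ in $\Gamma_{d_1},\Gamma_{d_2}$. Then $\gamma_d\gamma_{d'}^{-1}$ is a real multiple of $\sigma_1\bar\sigma_2$. Since $d_1,d_2$ are coprime, the maps $\sigma\mapsto(\sigma_1,\sigma_2)\mapsto\sigma_1\bar\sigma_2$ are bijections $\Gamma_{d_1d_2}\to\Gamma_{d_1}\times\Gamma_{d_2}\to\Gamma_{d_1d_2}$. So by \eqref{hecke} the second factor equals
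$$
\sum_{d,d'\mid m}\frac{\#\Gamma_m}{\#\Gamma_{d_1d_2}}\langle T_{d_1d_2}\phi,\phi\rangle\ll m\sum_{d,d'\mid m}\frac{\tau(d_1d_2)}{\sqrt{d_1d_2}}\ll m\tau(m).
$$
Therefore $\|N-M\|_2^2\ll M^2/\tau(m)$. As $\tau(m)=(\ell+1)^k\gg(\log M)^k$, this is \eqref{var} for $\psi$ supported on integers coprime to $P$.

Next we remove this restriction. For a fixed radius $r$ let $N^{(q)}=\sum_{a\in\cA_q}\one_{B(x(a),r)}$. For $p=\pi\bar\pi$ dividing $P$ we have
\begin{equation}\label{rec}
T_pN^{(q)}=N^{(pq)}+
\begin{cases}
2N^{(q)}&\text{if }p\nmid q,\\
(p-1)N^{(q/p)}&\text{if }p\,\|\,q,\\
pN^{(q/p)}&\text{if }p^2\mid q.
\end{cases}
\end{equation}
Indeed, the caps on the left have the centres $x(a\gamma)$ with $a\in\cA_q$ and $\gamma\in\Gamma_p$. If $p\nmid q$, the products $a\gamma$ run once through $\cA_{pq}\cup\pi\cA_q\cup\bar\pi\cA_q$. If $p\mid q$, the primitive products run once through $\cA_{pq}$. The others equal $pa'$ with $a'\in\cA_{q/p}$, and $a'$ occurs once for each $\gamma$ with $a'\bar\gamma\in\cA_q$. By (Q3) there are $p-1$ such $\gamma$ if $p\,\|\,q$, and $p$ otherwise.

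Now let $\ell$ be maximal with $P^\ell\le M^{1/2}$. Take any set of denominators divisible by $p^{\ell+2}$, for one prime $p\mid P$. For these \eqref{rec} gives
$$
N^{(q)}=V_\ell(T_p)N^{(q/p^\ell)}-pV_{\ell-1}(T_p)N^{(q/p^{\ell+1})}.
$$
We sum over $q$ with $r=\psi(q)$. On the right we obtain two counting functions with means at most $Mp^{-\ell}$. By Lemma \ref{lps} and \eqref{apriori}, these denominators contribute $\ll(\ell+1)p^{\ell/2}(1+Mp^{-\ell})$ to $\|N-M\|_2$, which saves a power of $M$.

The remaining denominators have the form $q_0q_1$ with $q_0\mid P^{\ell+1}$ and $(q_1,P)=1$. By \eqref{rec},
$$
N^{(p^lq)}=(V_l-2V_{l-1}+V_{l-2})(T_p)\,N^{(q)}\qquad\text{for }p\nmid q .
$$
So the part of $N$ belonging to $q_0$ arises from the counting function of $q_1\mapsto\psi(q_0q_1)$ by applying an operator which preserves constants and has norm $\ll\tau(q_0)\sqrt{q_0}$ on $L_0^2$. That counting function has mean $\ll M/q_0$, and \eqref{var} is already known for it. The total contribution is
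$$
\ll\sum_{q_0\mid P^{\ell+1}}\tau(q_0)\sqrt{q_0}\Big(1+\frac{M}{q_0(\log M)^{k/2}}\Big)\ll\frac M{(\log M)^{k/2}} .
$$
This proves \eqref{var} in general.

Finally let $\psi$ be as in the theorem. By (Q1), $4\mathcal{N}(\cdot,Q)$ is the sum of three rotated copies of the function $N$ formed with the odd $q\le Q$. Hence \eqref{var} holds with $\mathcal{N}(\cdot,Q)$ and $\Psi(Q)$ in place of $N$ and $M$. Put $t_n=\exp(n^{1/(C+1)})$, and let $I_n$ be the finite set of $Q$ with $t_n\le\Psi(Q)<t_{n+1}$. If $Q$ is the least or the greatest element of $I_n$, then Chebyshev's inequality with a large $k$ shows that
$$
|\mathcal{N}(\xi,Q)-\Psi(Q)|\le t_n(\log t_n)^{-C}
$$
outside a set of measure $O(n^{-2})$. Almost every $\xi$ lies in only finitely many of these exceptional sets. Since $\mathcal{N}(\xi,Q)$ is non-decreasing in $Q$, and $t_{n+1}-t_n\ll t_n(\log t_n)^{-C}$, the asymptotic formula follows for all large $Q$. In particular $\lambda(W(\psi))=1$.
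\end{proof}

Let us compare this proof with earlier ones. On the line, the overlap of two approximation sets may exceed its expected size by a product over certain prime factors of the denominators. That product is removed in \cite{bhhv,almtz} by averaging over shrunken copies of $\psi$, which is what costs extra divergence, and in \cite{km} by means of GCD graphs. On the sphere the corresponding product $J(q)J(s)$ is harmless. The difficulty is instead that the overlap is a sum of the values $\rho(qs-|v|^2)$, which has only boundedly many terms when $\psi(q)\asymp1/q$ and $s\asymp q$. Such a sum can exceed its mean by more than any power of $\log q$, so it has to be averaged over arbitrary sets of denominators.

This is the purpose of Lemma \ref{trilinear}. In the critical case $A$ and $B$ have density about $1/H$. The large sieve bound \eqref{S1} then saves only for moduli beyond $H$, and at that point \eqref{S2} saves nothing. The fourth moment bound \eqref{S3} bridges the gap. The weight $\kappa$ in \eqref{A1} is also essential: without it the error terms would involve $\sum q\psi(q)^2$, which may be far larger than $\Psi$.

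Several ingredients are borrowed. The decomposition in Lemma \ref{majorant} goes back to Erd\H{o}s \cite{erdos}, majorants for $\rho$ were constructed by Matthiesen \cite{matt}, and the sieve weight is from \cite{fh}. Estimates like \eqref{divisor} were used by Bourgain \cite{bourgain}. Close pairs on a single sphere were counted through multiplicative functions by Bourgain, Rudnick and Sarnak \cite{brs}. The step from an upper bound for pairs to equidistribution is a version of Linnik's ergodic method, as presented by Ellenberg, Michel and Venkatesh \cite{emv}. They treat one sphere at a time and allow a loss of a small power of its radius. Since Lemma \ref{overlap} has no such loss, we can move all denominators at once and need only about $\log\Psi$ steps. For this reason the divergence of the series may be arbitrarily slow.

\end{document}
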